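\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tO}{\tilde O}
\newcommand{\conc}{\diamond}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\val}{\operatorname{val}}

\title{Multiple Source Exact Distance Oracles of Near-Optimal Size\\
for Any Fixed Number of Edge Faults}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an undirected unweighted graph with $n$ vertices and a set $S$ of
$\sigma$ sources. We consider the query $\textsc{Query}(s,t,F)$: report the
distance from $s\in S$ to $t\in V$ after a set $F$ of at most $f$ edges has
failed. For $f=1$, Gupta and Singh (ICALP 2018) gave a data structure of
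size\footnote{Throughout, $f$ is a constant. The constants in $O(\cdot)$ and the
power of $\log n$ hidden by $\tO(\cdot)$ may depend on $f$.}
$\tO(\sigma^{1/2}n^{3/2})$ with $\tO(1)$ query time. For $f\ge2$, the known exact
oracles with this query time take $\Omega(n^2)$ space, even for one source. For
every fixed $f$, we give an exact oracle of size
$\tO(\sigma^{1/(f+1)}n^{2-1/(f+1)})$ with $\tO(1)$ query time. This size is
optimal up to polylogarithmic factors for all $\sigma$ and $f$.

The same proof gives an $f$ edge fault tolerant BFS structure with
$\tO(\sigma^{1/(f+1)}n^{2-1/(f+1)})$ edges. This matches the lower bound of
Parter (PODC 2015) up to polylogarithmic factors. A matching upper bound was
previously known only for $f\le2$.
\end{abstract}

\section{Introduction}

Links in a road or communication network go out of service from time to time,
and often several are down at once. In the \emph{fault tolerant} model, the
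network is preprocessed once. Each later question names a few failed links and
must be answered quickly for the network that remains.

We study exact distances in this model. The input is an undirected unweighted
graph $G=(V,E)$ on $n$ vertices and a set $S\subseteq V$ of $\sigma\ge1$ sources.
A \emph{distance oracle} must answer $\textsc{Query}(s,t,F)$, which asks for the
distance from $s\in S$ to $t\in V$ in $G-F$, where $F\subseteq E$ and $|F|\le f$.
For one fault, Gupta and Singh~\cite{GS18} achieved size
$\tO(\sigma^{1/2}n^{3/2})$ and query time $\tO(1)$. For two or more faults, to our
knowledge, such a query time was available only from all-pairs oracles, which
take $\Omega(n^2)$ space. Das and Gupta~\cite{DaG26} single out subquadratic
space for one source and $f\ge2$ as a main question of the area. They obtain it
for $f=2$ with $(1+\epsilon)$-approximate answers. We settle the exact problem,
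up to polylogarithmic factors, for every fixed $f$ and every $\sigma$.

\begin{theorem}\label{thm:main}
For every fixed $f\ge1$, there is a data structure of size
$\tO(\sigma^{1/(f+1)}n^{2-1/(f+1)})$ that answers every $\textsc{Query}(s,t,F)$
exactly in $\tO(1)$ worst-case time. Any data structure for this problem needs
$\Omega(\sigma^{1/(f+1)}n^{2-1/(f+1)})$ bits in the worst case, whatever its
query time.
\end{theorem}

For example, one source and two faults need only $\tO(n^{5/3})$ space. The case
$f=1$ is the theorem of~\cite{GS18}. Our oracle never errs and can be built in
expected time $n^{O(f)}$. We do not optimize this time or the logarithmic
factors, and we do not treat vertex faults.

For $f\ge3$, the space bound is new even if the query time is unrestricted. The
usual way to save space is to store a \emph{fault tolerant BFS structure}, that
is, a subgraph in which every query has the same answer as in $G$. The best
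bound on its size was $\tO(\sigma^{1/2^f}n^{2-1/2^f})$~\cite{BGPV17}. Our proof
improves this too.

\begin{theorem}\label{thm:subgraph}
For every fixed $f\ge1$, $G$ has a subgraph $G'$ with
$\tO(\sigma^{1/(f+1)}n^{2-1/(f+1)})$ edges such that $G'-F$ and $G-F$ have the
same $S\times V$ distances for every set $F$ of at most $f$ edges.
\end{theorem}

\subsection{Related Work}

For all pairs, oracles with $\tO(n^2)$ size and $\tO(1)$ query time were given by
Demetrescu et al.~\cite{DTCR08} for one fault and by Duan and Pettie~\cite{DP09}
for two. For any fixed number of edge faults in undirected graphs, Duan and
Ren~\cite{DR22} obtained size $O(n^4)$, and Dey and Gupta~\cite{DG24} reduced
this to $\tO(n^2)$. These results allow edge weights.

For $\sigma$ sources and one fault, Bil\`o et al.~\cite{BCGLPP18} obtained size
$\tO(\sigma^{1/2}n^{3/2})$ with query time $\tO(\sqrt{n\sigma})$, which was then
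improved in~\cite{GS18}. Later work on one source and one fault made the
construction deterministic and faster~\cite{BCFS21,DG22}. The
paper~\cite{BCFS21} also achieves $O(n^{3/2})$ words and proves a lower bound of
$\Omega(n^{3/2})$ bits.

Fault tolerant BFS structures were introduced by Parter and Peleg~\cite{PP13},
who found their optimal size for $f=1$. Parter~\cite{Par15} proved the lower
bound $\Omega(\sigma^{1/(f+1)}n^{2-1/(f+1)})$. It was matched for $f=2$ by
Parter~\cite{Par15} for one source and by Gupta and Khan~\cite{GK17} for many.
Parter and Petruschka~\cite{PP26} list the gap for $f\ge3$ as a major open
problem. Bodwin and Parter~\cite{BP23} showed that consistent and stable
tie-breaking alone cannot improve on the bound of~\cite{BGPV17}.

\subsection{Comparison with Previous Techniques}

Gupta and Singh observe that their difficult replacement paths have distinct
integer lengths. So only $X$ of them can exceed the original distance by less
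than $X$. With several faults the lengths need not be distinct. We show that a
bound of $\tO(X)$ nevertheless holds, in the form of a data structure
(Lemma~\ref{lem:narrow}). A dimension count in the cycle space then gives the
exponent $1/(f+1)$ (Lemma~\ref{lem:gap}). These two lemmas are the main new
ideas.

Several ingredients come from earlier work. Duan and Ren~\cite{DR22} find a
vertex of an unknown replacement path by storing the fault set that maximizes
the distance. Dey and Gupta~\cite{DG24} restrict this maximization to faults far
from the endpoints. We use both ideas. Our receding paths are a one-sided form
of the trapezoid condition of Chechik et al.~\cite{CCFK17}. The regions of
Section~\ref{sec:local} are in the spirit of unbreakable
decompositions~\cite{CLPPS14} and connectivity mimicking networks~\cite{CDK21}.

\section{Preliminaries}

We work on a word RAM with $\Theta(\log n)$-bit words and assume that $n$ is
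large. Our notation is as follows.

\begin{itemize}[noitemsep]
\item $\rho=(n/\sigma)^{1/(f+1)}$ and $N=n/\rho=\sigma\rho^f$. Our target size is
$\tO(nN)$.
\item A \emph{fault set} $F$ is a set of at most $f$ edges, and $V(F)$ is the set
of their endpoints. Distances in $G$ and $G-F$ are written $d$ and $d_F$.
\item $|P|$ is the number of edges of a path $P$, $P[x,y]$ is a subpath, and
$\conc$ is concatenation.
\item Give the $i$-th edge the weight $1+2^{-i}$. The unique lightest $x$--$y$
path in $G-F$ is the \emph{preferred path} $\pi_F(x,y)$. It has $d_F(x,y)$ edges,
and its subpaths and reversal are preferred for the same $F$. There are
$n^{O(f)}$ preferred paths. The weights have no other use.
\item A path $\pi(x,y)=\pi_\emptyset(x,y)$ is \emph{basic}. The basic paths from
$x$ form a tree $T_x$.
\item When $s$ and $F$ are understood, $\tau(x)=d_F(s,x)$ is the \emph{time} of
$x$.
\end{itemize}

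A shortest path from $x$ to the nearest vertex of $V(F)$ contains no fault.
Hence, if $\tau(x)<\infty$,
\begin{equation}\label{eq:time}
d(x,V(F))\ \ge\ \min_{u\in V(F)}|\tau(x)-\tau(u)|.
\end{equation}

Afek et al.~\cite{ABKCM02} proved that, after $f$ edge faults in an undirected
graph with positive weights, a shortest path consists of at most $f+1$ original
shortest paths and at most $f$ edges. Every edge is a basic path, so we have the
following.

\begin{lemma}[\cite{ABKCM02}]\label{lem:pieces}
A preferred path is a concatenation of at most $2f+1$ basic paths.
\end{lemma}

\begin{lemma}[Baswana, Choudhary and Roditty~\cite{BCR16}]\label{lem:bcr}
Every directed graph with a source $v$ has a subgraph of maximum in-degree at
most $2^f$ that preserves reachability from $v$ after the deletion of any set of
at most $f$ arcs.
\end{lemma}

The next lemma is the standard random separation argument (compare~\cite{WY13}).

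\begin{lemma}\label{lem:sep}
Suppose we are given $n^{O(1)}$ pairs $(A_q,B_q)$ of disjoint sets, with
$|A_q|=O(1)$ and $|B_q|=\tO(1)$. They can be split into $\tO(1)$ classes such that
$A_p\cap B_q=\emptyset$ for all $p,q$ in the same class.
\end{lemma}
\begin{proof}
Let $b\ge1$ bound every $|B_q|$. Colour each element red independently with
probability $1/(b+1)$. With probability $\Omega((b+1)^{-|A_q|})$, all of $A_q$ is
red and none of $B_q$ is. With high probability, each pair succeeds in one of
$\tO(1)$ independent colourings. Classify the pairs by their first success.
\end{proof}

\subsection{Terminals and Cells}\label{sec:shared}

Two structures, of total size $\tO(nN)$, are shared by all parts of the oracle.

\paragraph{Terminals.}
For each $i\ge0$ with $2^i\le n$, random sampling gives a set $R_i$ of
$O(2^{-i}n\log n)$ vertices that meets every preferred path with at least $2^i$
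vertices. In particular, $R_0=V$. When $2^i\ge\rho$, we store $d(o,x)$ for all
$o\in R_i$ and $x\in V$.

\paragraph{Cells.}
For each $r\ge1$ there is a random partition of $V$ into \emph{cells} with two
properties. Each cell induces a connected subgraph of diameter at most $r$, and
a ball of radius $a\ge1$ is split with probability $O(a\log n/r)$. This is the
exponential shift clustering of Miller, Peng and Xu~\cite{MPX13}, conditioned on
its diameter bound. (A ball can be split only if the two smallest shifted
distances to its centre differ by at most $2a$.) We call $r$ the \emph{scale}.

A \emph{trial} draws one partition for each power of two $r\le n^2$. Each
requirement below is met by a single trial with probability at least $1/2$, using
Markov's inequality for the second. By a union bound, we can fix $O(\log n)$
trials that meet them all.
\begin{enumerate}[label=(C\arabic*),noitemsep]
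\item Every ball of integer radius $a\in[1,4n]$ lies in some cell of scale
$O(a\log n)$.
\item Every preferred path $W$ has a trial in which $\sum_r c_r=O(\log^2n)$. Here
$c_r$ counts the edges, among the first $96r$ edges of $W$, that join different
cells of scale $r$.
\end{enumerate}
We fix a spanning tree of every cell. Each vertex stores the $O(\log^2n)$ cells
that contain it and its preorder number in each of their trees.

\subsection{Receding Paths}

We will have to check that a path avoids the faults without storing the path.

\begin{definition}
A path $W=x_0x_1\dots x_k$ \emph{recedes} from a fault set $F$ if
$W=\pi_F(x_0,x_k)$ and $d(x_m,V(F))\ge m/3$ for all $0\le m<k$.
\end{definition}

Suppose that $W$ is a subpath of some $\pi_F(s,\cdot)$, read in either direction.
Suppose also that no vertex of $V(F)$ has time strictly between $\tau(x_0)$ and
$\tau(x_0)\pm\Delta$, where the sign is the direction of $W$. By~\eqref{eq:time},
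$d(x_m,V(F))\ge\min\{m,\Delta-m\}$ for $m\le\Delta$. So in this situation,
\begin{equation}\label{eq:recede}
|W|\le\lceil3\Delta/4\rceil\quad\Longrightarrow\quad W\text{ recedes from }F.
\end{equation}

A \emph{sketch} is a list of $\tO(1)$ cells and edges. It \emph{covers} an edge
that is listed or has both ends in one listed cell. This can be tested in
$\tO(1)$ time.

\begin{lemma}\label{lem:sketch}
Every path $W$ that recedes from some fault set can be given a sketch so that the
following hold.
\begin{enumerate}[label=(\alph*),noitemsep]
\item The sketch covers every edge of $W$. It covers no edge of any fault set
from which $W$ recedes.
\item Consider $n^{O(1)}$ pairs $(F_q,W_q)$, where $W_q$ recedes from $F_q$ and
all $W_q$ have the same first vertex. They can be split into $\tO(1)$ classes such
that, for $p,q$ in the same class, the sketch of $W_q$ covers no edge of $F_p$.
\end{enumerate}
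\end{lemma}
\begin{proof}
Let $W=x_0\dots x_k$ and $y=x_0$. Use the trial that (C2) gives for $W$. If
$d(y,x_m)\ge16$, assign the edge $x_mx_{m+1}$ to the scale $r$ with
$16r\le d(y,x_m)<32r$. If the edge lies inside a cell of that scale, list the
cell. List all other edges of $W$ individually. This sketch covers $W$.

Let $W$ recede from $F$. The path $\pi(y,x_m)$ either avoids $F$ and has length
$m$, or visits $V(F)$. So $m/3\le d(y,x_m)\le m$ for $m<k$. Hence at most $48$
edges have no scale, and the edges of scale $r$ are among the first $96r$. The
latter contribute at most $c_r$ edges and $c_r+1$ cells, so the list has size
$O(\log^2n)$. A cell listed for $x_mx_{m+1}$ has diameter at most $r\le m/16$, so
it misses $V(F)$. This proves~(a).

For (b), first split the pairs by trial. Call a cell $K$ of this trial, of scale
$r$, \emph{eligible} if $15r\le d(y,K)<32r$. All listed cells are eligible. A
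vertex $u$ of such a cell has $15r\le d(y,u)<33r$, so each vertex lies in $O(1)$
eligible cells. Let $A_q$ consist of the edges of $F_q$ and the eligible cells
that contain one of them. Let $B_q$ be the sketch of $W_q$, and apply
Lemma~\ref{lem:sep}.
\end{proof}

\section{Our Approach}\label{sec:approach}

The oracle walks from $t$ back to $s$ in a constant number of jumps. For each
jump, it needs a short list of candidates for the last part of a shortest path.
We first isolate the problem of producing this list. Fix a vertex $t$.

\begin{definition}
A path $W$ from $z$ to $t$ is \emph{good} for $(s,F)$ if it avoids $F$ and
$d_F(s,z)+|W|=d_F(s,t)<\infty$. A \emph{safe family} for $t$ is a set $\QQ$ of
\emph{scenarios} $q=(s_q,F_q)$, with $s_q\in S$ and $F_q$ a fault set. Each
scenario has a \emph{tail} $W_q$, which is a good path for it. We require that no
$F_p$ contains an edge of any $W_q$, for $p,q\in\QQ$.
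\end{definition}

\begin{theorem}\label{thm:selector}
Every safe family has a data structure of size $\tO(N)$, called a
\emph{selector}, that keeps the names of $\tO(N)$ of its tails. On any input
$(s,F)$, it lists $\tO(1)$ kept tails in $\tO(1)$ time. If $(s,F)$ is in the family,
one of the listed tails is good for it.
\end{theorem}

The selector may consult the shared structures of Section~\ref{sec:shared}. The
good tail that it lists may belong to another scenario.

Let $z_q$ be the first vertex of $W_q$, and put
\[
P_q=\pi_{F_q}(s_q,z_q),\qquad Q_q=P_q\conc W_q,\qquad D_q(x)=d_{F_q}(x,t).
\]
Then $Q_q$ is a shortest $s_q$--$t$ path in $G-F_q$. For $v\in Q_q$, we say that
$p$ \emph{hits $q$ after $v$, at $x$,} if $Q_q[v,t]$ has an edge of $F_p$ whose
later endpoint is $x$. By safety, that edge lies on $P_q$. For a fixed $p$ there
are at most $2f$ possible vertices $x$.

\begin{definition}
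A \emph{bundle} is a pair $(v,\BB)$, where $\BB\subseteq\QQ$ and $v\in P_q$ for all
$q\in\BB$. Its \emph{leader} is a member that maximizes $D_q(v)$. It has
\emph{width} $X$ if, for each vertex $x$, the set
$\{D_q(x): q\in\BB,\ x\in P_q[v,z_q]\}$ is contained in the union of two intervals
of $X$ consecutive integers.
\end{definition}

The sets $\BB$ are used only in preprocessing and are not stored. A width bound
remains valid if we discard members, or move $v$ to a later vertex common to the
remaining paths $P_q$.

\begin{lemma}\label{lem:avoid}
If $v\in Q_q$ and $p$ does not hit $q$ after $v$, then every $x\in Q_q[v,t]$
satisfies
\[0\le D_q(x)-D_p(x)\le D_q(v)-D_p(v).\]
\end{lemma}
\begin{proof}
The path $Q_q[v,t]$ survives in $G-F_p$. So $D_p(x)\le D_q(x)$ and
$D_p(v)-D_p(x)\le|Q_q[v,x]|=D_q(v)-D_q(x)$.
\end{proof}

In particular, the members of a bundle that its leader does not hit after $v$
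form a bundle of width $1$. The next lemma deals with such ties.

\begin{lemma}\label{lem:ties}
Let $(v,\BB)$ be a bundle and $p$ a scenario. Suppose that, for every $q\in\BB$,
$p$ does not hit $q$ after $v$ and $D_q(v)\le D_p(v)$. Then some set of at most
$2^f$ tails contains a good tail for every member of $\BB$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:avoid}, $D_q=D_p$ along $Q_q[v,t]$. Form the union of the paths
$P_q[v,z_q]$, each directed away from $v$. The function $D_p$ drops by one along
every arc, so no edge appears in both directions. Add a sink, with one arc into
it from each distinct vertex $z_q$. Label this arc with the tail of some member
that starts there. That tail has length $D_p(z_q)$. Thus every path from $v$ to
the sink describes a $v$--$t$ walk of length $D_p(v)$.

Apply Lemma~\ref{lem:bcr}, and keep the labels of the remaining arcs into the
sink. For $q\in\BB$, the sink is reachable without using $F_q$, and so it is
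reachable in this way through a kept arc. The label of that arc avoids $F_q$ by
safety. As $v\in Q_q$ and $D_p(v)=D_q(v)$, the label is good for $q$.
\end{proof}

\subsection{Classifying the Fault Sets}

For $1\le j\le f$, let $\ell_j=\lceil\rho^j\rceil$ and $L_j=\kappa\ell_j$. Here
$\kappa=\Theta(\log n)$ is an integer with a sufficiently large implied constant.
Put $L_0=0$ and $L_{f+1}=\infty$.

\begin{lemma}\label{lem:gap}
Every fault set $F$ has a \emph{type} $j\in\{0,\dots,f\}$ with the following
property. If $d_F(x,y)$ is finite and at most $L_{j+1}$, then
$d_F(x,y)\le d(x,y)+2fL_j$.
\end{lemma}
\begin{proof}
View edge sets as vectors over $\mathbb F_2$. Call an edge set \emph{even} if
every vertex has even degree in it. Let $C_j\subseteq\mathbb F_2^F$ be the span of
the sets $Z\cap F$, over all even $Z$ with $|Z|\le2L_j$. The chain
$C_0\subseteq\dots\subseteq C_{f+1}$ lies in a space of dimension at most $f$. So
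$C_j=C_{j+1}$ for some $j\le f$.

Let $x,y$ be as in the statement. The set $\pi(x,y)+\pi_F(x,y)$ is even and has at
most $2L_{j+1}$ edges. So $\pi(x,y)\cap F\in C_{j+1}=C_j$. Hence there are
$k\le f$ even sets $Z_1,\dots,Z_k$, each of size at most $2L_j$, such that
$\pi(x,y)+Z_1+\dots+Z_k$ has no edge of $F$. For $x\ne y$, the odd vertices of
this edge set are exactly $x$ and $y$. It therefore contains an $x$--$y$ path,
and it has at most $d(x,y)+2fL_j$ edges.
\end{proof}

We build a separate selector for each type. Fix $j$, assume that every $F_q$ has
type $j$, and put $w=2fL_j$. Note that $w+1=\tO(\rho^j)$.
Section~\ref{sec:narrow} shows that a bundle of width $X$ has a selector of size
$\tO(X)$. There are now two cases.

\begin{enumerate}
\item ($j=f$) For $x\in P_q$ we have $d(x,t)\le D_q(x)\le d(x,t)+w$. So the
scenarios with source $s$ form a bundle at $s$ of width $w+1$. The total size is
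$\tO(\sigma\rho^f)=\tO(N)$.

\item ($j<f$) Sections~\ref{sec:reduce} and~\ref{sec:local} split the scenarios
into $\tO(n/\ell_{j+1})$ bundles of width $2w+1$. They also show how to list
$\tO(1)$ candidates for the bundle of a scenario. The total size is
$\tO(\rho^j\cdot n/\rho^{j+1})=\tO(N)$.
\end{enumerate}

Thus Lemmas~\ref{lem:narrow} and~\ref{lem:reduce} below prove
Theorem~\ref{thm:selector}. Section~\ref{sec:data} builds the oracle from
selectors, and Section~\ref{sec:lower} proves the lower bound.

\section{Analysing Bundles of Small Width}\label{sec:narrow}

\begin{lemma}\label{lem:narrow}
The members of a bundle of width $X$ have a selector of size $\tO(X)$ with query
time $\tO(1)$.
\end{lemma}

We prove this by recursion. Each bundle $(v,\BB)$ carries a tree $T$, which is the
full subtree below $v$ in some $T_o$. Initially $T=T_v$. We use the heavy-light
decomposition~\cite{ST83}: the edge from a vertex to its child with the largest
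subtree is heavy, with ties broken by a fixed vertex order. Let $H$ be the heavy
path that starts at $v$. The \emph{level} of a vertex of $T$ is the number of light
edges above it in $T$, which is at most $\log_2n$.

The \emph{stem} of $q$ is the longest prefix of $P_q[v,z_q]$ that descends in $T$.
The \emph{rank} of $q$ is the triple $(\alpha,\beta,\gamma)$, ordered
lexicographically, where
\begin{itemize}[noitemsep]
\item $\alpha$ is the least number of basic paths that make up the part of
$P_q[v,z_q]$ after the stem, or $0$ if this part has no edge;
\item $\beta$ is the number of edges of $F_q$ in $T$;
\item $\gamma=0$ if $H$ contains an edge of $F_q$, and $\gamma=1$ otherwise.
\end{itemize}
By Lemma~\ref{lem:pieces} there are $O(1)$ ranks. We split every bundle so that all
its members have the same rank.

In this section, all hits are after $v$. When $q$ is hit at $x$, we may
\emph{move} it to a bundle at $x$, as follows.
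\begin{itemize}[noitemsep]
\item If the hit edge lies after the stem, the new tree is $T_x$. The new stem
includes the rest of the basic path that contained the hit edge, so $\alpha$
decreases.
\item If the hit edge lies on the stem, the new tree is the subtree of $T$ below
$x$. Then $\alpha$ is unchanged and $\beta$ does not increase.
\end{itemize}
A group of scenarios moved to $x$ is split into $O(1)$ bundles by new tree and new
rank. We now choose the hits so that the rank drops in the second case too.

\subsection{No fault lies on $H$}

Here $\gamma=1$. Let $\lambda(q)$ be the least level of the lower endpoint of an
edge of $F_q$ in $T$, or $\infty$ if there is no such edge. Split $\BB$ into
$O(\log n)$ parts by $\lambda$. In each part, Lemma~\ref{lem:ties} handles the
members that the leader does not hit. Move every other member $q$ to a vertex $x$
at which the leader hits it.

Suppose that the hit edge lies on the stem. It is a fault of the leader, so $x$
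has level at least $\lambda(q)$. Let $e\in F_q$ be an edge attaining
$\lambda(q)$. If $e$ is not in the subtree below $x$, then $\beta$ decreases.
Otherwise the tree path from $x$ to the lower endpoint of $e$ has no light edge,
and $\gamma$ becomes $0$.

We obtain $O(\log n)$ bundles of width $X$ and smaller rank. The query algorithm
visits all of them, and also lists the tails given by Lemma~\ref{lem:ties}.

\subsection{Some fault lies on $H$}

Here $\gamma=0$. We may assume that $X=2^b\le2n$. After splitting the bundle in
two, there is an integer $M$ such that $\val(q):=D_q(v)-M$ lies in $[0,X)$ for all
members. Let $a(q)$ be the position along $H$ of the first edge of $F_q$ on $H$.
The stem of $q$ avoids $F_q$, so it uses no edge of $H$ in position $a(q)$ or
later.

For each integer $0\le\theta\le\max_q\val(q)$, let $p_\theta$ maximize $a(\cdot)$
among the members of value at least $\theta$. Then $a(p_\theta)$ is
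non-increasing in $\theta$. For a member $q$, define
\[
\mu=\max\{\theta:a(p_\theta)\ge a(q)\},\qquad
\theta_i=2^i\lfloor\mu/2^i\rfloor\quad(0\le i\le b).
\]
We have $\mu\ge\val(q)$, since $q$ is a candidate for $p_{\val(q)}$. Also
$a(p_{\theta_i})\ge a(q)$ for every $i$.

Suppose first that $p_\mu$ does not hit $q$. As $\val(q)\le\mu\le\val(p_\mu)$,
Lemma~\ref{lem:ties} handles all such members with the same $\mu$ together. This
keeps $O(X)$ tails in total.

Otherwise, let $i$ be the largest index such that $p_{\theta_i}$ hits $q$, say at
$x$. Move $q$ to $x$, and group the moved members by $(i,\theta_i,x)$.

\paragraph{The rank drops.}
Suppose that the hit edge lies on the stem. Since $a(p_{\theta_i})\ge a(q)$, it is
not an edge of $H$. So the subtree below $x$ is disjoint from $H$, and $\beta$
decreases.

\paragraph{The widths sum to $O(X\log n)$.}
If $i<b$, then $\theta_{i+1}$ is determined by $(i,\theta_i)$, and
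$p=p_{\theta_{i+1}}$ hits no member of the group. Moreover,
\[D_q(v)-D_p(v)\le\mu-\theta_{i+1}<2^{i+1}.\]
By Lemma~\ref{lem:avoid}, the group has width $2^{i+1}$. If $i=b$, it inherits the
width $X=2^b$. There are $O(X/2^i)$ groups with index $i$, which proves the claim.

\paragraph{The group can be found.}
For each $\theta$, consider the first $a(p_\theta)$ edges of $H$, read backwards.
Since $H$ is basic, this path recedes from $\emptyset$, and also from $\{e\}$ for
every later edge $e$ of $H$. Store its sketch. By Lemma~\ref{lem:sketch}(a), the
sketch covers an edge of $H$ exactly when the position of that edge is at most
$a(p_\theta)$.

So, given the first fault on $H$, binary search finds $\mu$ in $\tO(1)$ time. The
query algorithm runs this search for every edge of $F$. For each result $\mu$, it
lists the tails stored for $\mu$ and visits the $O(\log n)$ groups
$(i,\theta_i,x)$. A search with a wrong edge only adds candidates.

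\medskip
In both cases we store a table of size $\tO(X)$ and create bundles of smaller rank
and total width $O(X\log n)$. The query algorithm visits $O(\log n)$ of them. The
recursion has constant depth, so Lemma~\ref{lem:narrow} follows.\qed

\section{From Arbitrary Paths to Bundles of Small Width}\label{sec:reduce}

Let all fault sets have type $j<f$. Put $\ell=\ell_{j+1}$ and $h=n/\ell$. Note
that $\rho\le\ell\le2n$ and $\sigma=O(h)$.

Consider an assignment of objects, such as vertices or bundles, to scenarios. We
call it \emph{findable} if it uses $\tO(h)$ objects, and a structure of size
$\tO(h)$ maps $(s_q,F_q)$ to a list that contains the object of $q$. The structure
must run in $\tO(1)$ time on every input. An assignment stays findable if we split
each object into $\tO(1)$ objects or merge objects, since pointers from old objects
to new ones suffice. We perform only $O(1)$ rounds of these operations.

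\begin{lemma}\label{lem:reduce}
The scenarios have a findable partition into bundles of width $2w+1$.
\end{lemma}

Each \emph{active} scenario $q$ has a \emph{position} $v\in P_q$, and the
positions are findable. Initially all scenarios are active and $v=s_q$. A
scenario \emph{retires} when it is placed in its final bundle.

The \emph{critical times} of $q$ are the finite times $\tau(u)$ for $u\in V(F_q)$,
together with $\tau(z_q)+1$. We work in phases. At the start of a phase, let $c$
be the least critical time of $q$ greater than $\tau(v)$. We keep $c$ fixed
during the phase and call $c-\tau(v)$ the \emph{gap} of $q$. Once its gap is at
most zero, $q$ waits for the next phase. We show that four steps make every active
scenario retire or wait. There are at most $2f+1$ critical times, and no position
reaches time $\tau(z_q)+1$. So every scenario retires within $2f+1$ phases.

To \emph{advance} a bundle $(v,\BB)$, take its leader $p$. The members that $p$
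does not hit after $v$ retire as a bundle of width $1$. Every other member takes
as its new position a vertex at which $p$ hits it after $v$. If the bundles are
findable, so are the new positions and the retired bundles.

\paragraph{Step 1: leave the earlier faults behind.}
Let $q$ have position $v_0$ and gap $\Delta_0>0$. Take the first
$\lceil3\Delta_0/4\rceil$ edges of $P_q[v_0,z_q]$, or all of them if there are
fewer. By~\eqref{eq:recede}, this prefix recedes from $F_q$. Group the scenarios by
position, split each group by Lemma~\ref{lem:sketch}(b), and advance the resulting
bundles. No leader has a fault on the prefix of a member of its bundle. So, if
$q$ is still active, its new position $v_1$ has gap $\Delta_1<\Delta_0/4$.

\paragraph{Step 2: find a terminal.}
Repeat Step 1 from $v_1$. This gives a position $v_2$ with gap
$\Delta_2<\Delta_1/4$. If $\Delta_2\le\ell$, the scenario skips the rest of this
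step and Step~3.

Otherwise choose $i$ with $2^{i+1}\le\Delta_1<2^{i+2}$. Then
$2^i>\Delta_1/4>\ell$. Every $x\in P_q[v_1,v_2]$ has $c$ as its nearest critical
time. So~\eqref{eq:time} gives
\begin{equation}\label{eq:ball}
d(x,V(F_q))\ge c-\tau(x).
\end{equation}
In particular, $d(v_1,v_2)<\Delta_1\le d(v_1,V(F_q))$. Hence $\pi(v_1,v_2)$ avoids
$F_q$ and equals $P_q[v_1,v_2]$. This path has more than $3\Delta_1/4>2^i$ edges,
so it contains a vertex of $R_i$. Let $o$ be the first one.

The vertex $o$ is determined by $v_1$, $v_2$ and $i$. Each bundle of this step has
only $O(\log n)$ choices of $(v_2,i)$. So the pairs $(i,o)$ are findable.

\paragraph{Step 3: approach the next critical time.}
Put
\[k=\big\lfloor\min\{d(o,V(F_q)),\,2^{i+2}\}/\ell\big\rfloor,\]
and form one bundle at $o$ for each triple $(i,o,k)$. The number of triples is at
most
\[\sum_{i:\,2^i>\ell}|R_i|\,(2^{i+2}/\ell+1)=\tO(h).\]
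Since $2^i>\rho$, the query algorithm can compute $k$ from the stored distances.
So these bundles are findable. Advance them.

Every fault endpoint of the leader is at distance at least $k\ell$ from $o$.
By~\eqref{eq:ball} and $c-\tau(o)\le\Delta_1<2^{i+2}$, we have
$k\ell>c-\tau(o)-\ell$. So a new position $x$ satisfies
$\tau(x)\ge\tau(o)+k\ell>c-\ell$.

\paragraph{Step 4: pass the critical time.}
Every active scenario now has gap at most $\ell$. The next lemma completes the
phase, and with it the proof of Lemma~\ref{lem:reduce}.

\begin{lemma}\label{lem:local}
Suppose that the positions are findable. We can retire some scenarios into
findable bundles of width $2w+1$, and give every other scenario $q$ a new position
at least $\ell$ edges further along $P_q$. The new positions are findable.
\end{lemma}

\section{Passing a Nearby Fault}\label{sec:local}

We now prove Lemma~\ref{lem:local}. For each position $v$, use (C1) to fix a cell
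$K$ of scale $r=O(\ell\log n)$ that contains the ball of radius $2\ell$ around
$v$. Deleting a fault set breaks a BFS tree of $G[K]$ into at most $f+1$ subtrees,
each of diameter at most $2r$. So each component of $G[K]-F_q$ has diameter at
most $(f+1)(2r+1)$. We choose $\kappa$ so that this is at most $\kappa\ell$.
Lemma~\ref{lem:gap} then gives, for every scenario $q$,
\begin{equation}\label{eq:local}
x,y\text{ are connected in }G[K]-F_q\quad\Longrightarrow\quad
d_{F_q}(x,y)\le d(x,y)+w.
\end{equation}
Thus, up to an error of $w$, only connectivity matters inside $K$.

We also give each scenario an \emph{exit} $y_q\in Q_q[v,t]$. If
$|Q_q[v,t]|<2\ell$, the exit is $t$. Otherwise it is a vertex between $\ell$ and
$2\ell$ edges after $v$. There are polynomially many scenarios, so random sampling
lets us take all exits from a set $Y$ of $\tO(h)$ vertices. Note that
$Q_q[v,y_q]$ lies inside $K$.

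\subsection{Decomposing a cell}

Give capacity $f+1$ to every edge that lies on a tail, and capacity $1$ to all
other edges. By safety, the edges of every $F_q$ have capacity $1$. Let $U$ induce
a connected subgraph. For $A\subseteq U$, let $\cp(A)$ be the total capacity of the
edges between $A$ and $U\setminus A$. Call $A$ \emph{small} if $|A|\le|U|/2$ and
$\cp(A)\le f$.

\begin{lemma}\label{lem:children}
There are disjoint, nonempty, connected small sets, called the \emph{children} of
$U$, such that every small set is contained in the union of at most $2f$ children.
\end{lemma}
\begin{proof}
Counting edges gives
$\cp(A\setminus B)+\cp(B\setminus A)\le\cp(A)+\cp(B)$. So
$\cp(A\setminus B)\le\cp(A)$ or $\cp(B\setminus A)\le\cp(B)$.

We can therefore \emph{insert} a small set $A$ into a disjoint family of small
sets. First delete the members contained in $A$. Then, for each other member $B$
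in turn, replace $A$ by $A\setminus B$ or $B$ by $B\setminus A$, whichever does not
increase the capacity. Finally add $A$ and discard empty sets. The result is a
disjoint family of small sets that covers the old family and the original $A$. Its
total capacity is at most the old total, plus $f$, minus the capacity of the
members deleted at the start.

Repeated insertion gives a disjoint family that covers all small sets. Take such
a family of least total capacity, and split its members into connected components.
The members stay small and the total does not change. Each member has capacity at
least $1$, as $U$ is connected. A small set $A$ contains at most $f$ members, since
otherwise inserting $A$ would lower the total. Any other member that meets $A$ is
connected, so it contains an edge leaving $A$. There are at most $f$ such members.
\end{proof}

The children can be computed by inserting small sets as long as this lowers the
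total capacity.

Apply the lemma recursively, starting from $K$. We call $K$ and all its
descendants \emph{regions}. The recursion has depth $O(\log n)$. So only
$O(\log n)$ edges of $G[K]$ leave a region, and none of them lies on a tail. Their
endpoints inside the region are its \emph{portals}.

Two children of $U$ are \emph{adjacent} if an edge joins them. Each child is
adjacent to at most $f$ others. The \emph{halo} of a child is the union of the
$O(1)$ children of $U$ within $2f$ adjacency steps of it, itself included. A
scenario $q$ \emph{marks} a child if its halo meets $V(F_q)$. The region $K$ is
always marked. Thus $q$ marks $O(1)$ children of each region, and $O(\log n)$
regions of $K$ in all.

\begin{lemma}\label{lem:giant}
The vertices of a region $U$ that lie in no child marked by $q$ belong to one
component of $G[U]-F_q$.
\end{lemma}
\begin{proof}
Let $A$ be a component with $|A|\le|U|/2$. It is small, and it contains a vertex of
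$V(F_q)$. It is connected and covered by at most $2f$ children. So every child that
meets $A$ is marked. At most one component has more than $|U|/2$ vertices.
\end{proof}

We store only the regions that meet $Y$. Over all the chosen cells, there are
$\tO(|Y|)=\tO(h)$ of them. Only $O(\log n)$ edges of the fixed spanning tree of $K$
leave a region. So a region, and also a halo, is a union of $O(\log n)$ intervals
of preorder numbers. For each chosen cell, we keep the halos of its stored regions
in an interval tree. This takes $\tO(h)$ space in total. Given a fault set and a
cell, it lists the marked stored regions in $\tO(1)$ time.

\subsection{Forming the bundles}

For a scenario $q$ at position $v$, let $U$ be the smallest region of $K$ that is
marked by $q$ and contains $y_q$. Let $u$ be the first vertex of the longest suffix
of $Q_q[v,y_q]$ that lies inside $U$. Either $u=v$, or $u$ is a portal entered by
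an edge that is on no tail. In both cases $u\in P_q$.

Group the scenarios by $(K,U,u)$. Each position $v$ gives $O(\log n)$ groups with
$u=v$. Each stored region gives $O(\log n)$ groups in which $u$ is a portal. So
there are $\tO(h)$ groups. They are findable: for each candidate position $v$, list
the marked stored regions of its cell, and try $v$ and all their portals.

Split each group by Lemma~\ref{lem:sep}. Here $A_q$ is the set of children of $U$
marked by $q$, and $B_q$ consists of the child of $U$ that contains $y_q$, if there
is one. These sets are disjoint by the choice of $U$. Let $(u,\BB)$ be a resulting
bundle, and let $p$ be its leader.

If $p$ hits $q\in\BB$ after $y_q$, we move $q$ to the vertex of the hit. Then
$y_q\ne t$, so $q$ has moved at least $\ell$ edges. Each bundle produces at most
$2f$ new positions, so these are findable.

The other members retire. It remains to bound the width of their bundle. Let $q$
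be one of them. Neither $y_p$ nor $y_q$ lies in a child of $U$ marked by $p$. By
Lemma~\ref{lem:giant}, they are connected in $G[U]-F_p$. The path $Q_p[u,y_p]$
joins $u$ to the same component. So~\eqref{eq:local} gives
\[D_p(u)\le|Q_q[u,y_q]|+w+D_p(y_q).\]
We also have $|Q_q[u,y_q]|+D_q(y_q)=D_q(u)\le D_p(u)$, since $p$ is the leader.
Finally $D_p(y_q)\le D_q(y_q)$, since $p$ does not hit $q$ after $y_q$. Together,
these give
\[
0\le D_q(y_q)-D_p(y_q)\le w\qquad\text{and}\qquad D_p(u)-w\le D_q(u)\le D_p(u).
\]
For $x\in Q_q[y_q,t]$, Lemma~\ref{lem:avoid} now gives
$D_q(x)\in D_p(x)+[0,w]$. For $x\in Q_q[u,y_q]$, we have
$D_q(x)=D_q(u)-d_{F_q}(u,x)$, and~\eqref{eq:local} gives
$D_q(x)\in D_p(u)-d(u,x)+[-2w,0]$. Neither interval depends on $q$, so the bundle
has width $2w+1$. This proves Lemma~\ref{lem:local}, and hence
Theorem~\ref{thm:selector}.\qed

\section{Building the Data Structure}\label{sec:data}

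From now on, the critical times of $(s,F)$ are $0$ and the finite times $\tau(u)$
for $u\in V(F)$. Suppose that $0<\tau(t)<\infty$. Let $c$ be the largest critical
time less than $\tau(t)$, and let $\Delta=\tau(t)-c$. We use two jumps to go from
$t$ to a vertex of time at most $c$. The first covers at least half of $\Delta$
and lands on a terminal. The second covers the rest.

\paragraph{The first jump.}
Fix $t$, and consider every pair $(s,F)$ with $0<\tau(t)<\infty$. Take the vertices
of $\pi_F(s,t)$ that are between $\lceil2\Delta/3\rceil$ and
$\lceil3\Delta/4\rceil$ edges before $t$. There are more than $\Delta/12$ of them.
So one of them lies in some $R_i$ with $2^i>\Delta/24$. Let the tail of $(s,F)$ be
the part of $\pi_F(s,t)$ from this terminal to $t$. By~\eqref{eq:recede}, the
reversed tail recedes from $F$.

Split the pairs into classes with the same $i$ and with tail lengths within a
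factor $4/3$ of each other. Split these further by Lemma~\ref{lem:sketch}(b). This
gives $\tO(1)$ safe families for $t$, and we build a selector for each. With each
kept tail we store its first vertex, its length, the index $i$ and the sketch of
its reversal. Over all $t$, the space is $\tO(nN)$.

To make a first jump from $t$, run all these selectors on $(s,F)$. \emph{Accept} a
listed tail if its sketch covers no edge of $F$.

\begin{lemma}\label{lem:first}
Every accepted tail avoids $F$. If $0<\tau(t)<\infty$, then some accepted tail is
good, and its first vertex $o\in R_i$ satisfies
$\tau(o)-c\le\min\{12\cdot2^i,\ d(o,V(F))\}$.
\end{lemma}
\begin{proof}
The first claim holds because a sketch covers its path. The selector of the class
of $(s,F)$ lists a good tail, which is accepted by Lemma~\ref{lem:sketch}(b). Its
length is at least $\frac34\cdot\frac23\Delta=\Delta/2$. Hence
$\tau(o)-c\le\Delta/2<12\cdot2^i$. If $\tau(o)>c$, then $c$ is a critical time
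nearest to $\tau(o)$, and~\eqref{eq:time} gives the other bound. If
$\tau(o)\le c$, that bound is trivial.
\end{proof}

\paragraph{The second jump.}
Fix $i$ and $o\in R_i$. For $0\le k\le12\cdot2^i$, we build a set $\WW_k$ of
$\tO(N)$ paths of length $k$ that end at $o$. The set $\WW_0$ consists of the
trivial path. Each path of $\WW_{k+1}$ is one edge followed by a path of $\WW_k$,
so it takes $O(1)$ space. Each level $k$ can list $\tO(1)$ of its paths in $\tO(1)$
time, with the following guarantee.

\begin{quote}
$(\ast)$ If $k\le d_F(s,o)<\infty$ and $F$ avoids all paths of
$\WW_0,\dots,\WW_{k-1}$, then level $k$ lists a path to $o$ that is good for
$(s,F)$.
\end{quote}

This is trivial for $k=0$. To build level $k+1$, consider all pairs $q=(s,F)$ that
satisfy the hypothesis of $(\ast)$ for $k+1$. Each has a good path $W\in\WW_k$,
starting at some $z\ne s$. Let $e_q$ be the last edge of $\pi_F(s,z)$, and let the
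tail of $q$ be $e_q\conc W$. All these fault sets avoid all paths of $\WW_k$. So
Lemma~\ref{lem:sep}, with $A_q=F$ and $B_q=\{e_q\}$, splits the pairs into $\tO(1)$
safe families for $o$. Level $k+1$ consists of their selectors, and $\WW_{k+1}$ is
the set of kept tails.

Two search trees record the first level at which an edge occurs, and the first
level at which a vertex starts a path. They hold only edges and vertices that do
occur. The total space is
\[\sum_i|R_i|\cdot O(2^i)\cdot\tO(N)=\tO(nN).\]

To make a second jump from $(o,i)$, use the search trees to find the least $k$ for
which one of the following holds:
\begin{enumerate}[label=(\roman*),noitemsep]
\item $k=12\cdot2^i$;
\item some path of $\WW_k$ contains an edge of $F$;
\item some path of $\WW_k$ starts at $s$.
\end{enumerate}
Accept the paths listed by level $k$ that avoid $F$. By the minimality of $k$, only
their first edges have to be tested.

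\begin{lemma}\label{lem:second}
If $\tau(o)<\infty$, then some accepted path is good, and
$k\ge\min\{12\cdot2^i,\ d(o,V(F)),\ \tau(o)\}$.
\end{lemma}
\begin{proof}
The set $F$ avoids all levels below $k$. If $\tau(o)<k$, then $(\ast)$ gives a good
path at level $\tau(o)$. That path starts at $s$, contrary to the choice of $k$. So
$k\le\tau(o)$, and $(\ast)$ applies to level $k$.

The bound on $k$ is clear in case (i). In case (ii), $d(o,V(F))\le k$. If (iii)
holds and (ii) does not, then $G-F$ has an $s$--$o$ path of length $k$, so
$\tau(o)\le k$.
\end{proof}

\subsection{Answering queries in $\tO(1)$ time}

Given $\textsc{Query}(s,t,F)$, we start with one branch, at $t$ and with length
$0$. In one round, every branch that is not at $s$ does the following.
\begin{enumerate}[noitemsep]
\item It makes a first jump, and splits into one branch per accepted tail.
\item Each new branch makes a second jump from its pair $(o,i)$, and splits into
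one branch per accepted path.
\end{enumerate}
A branch moves to the first vertex of each path that it takes and adds the length
of that path. After $2f+1$ rounds, we return the least length of a branch at $s$,
or $\infty$ if there is none.

Every accepted path avoids $F$, so the answer is at least $d_F(s,t)$. Conversely,
let $0<d_F(s,t)<\infty$, and follow the good paths of Lemmas~\ref{lem:first}
and~\ref{lem:second}. Since $c\ge0$, these lemmas give $k\ge\tau(o)-c$. So one round
takes this branch from $t$ to a vertex $t'$ with $\tau(t')\le c$, and adds exactly
$\tau(t)-\tau(t')$ to its length. The number of critical times below the current
time drops in each round. So the branch reaches $s$ within $2f+1$ rounds, with
length $d_F(s,t)$.

Each jump takes $\tO(1)$ time and creates $\tO(1)$ branches, and there are $O(1)$
rounds. Hence the query time is $\tO(1)$. The space is
$\tO(nN)=\tO(\sigma^{1/(f+1)}n^{2-1/(f+1)})$. Every random choice made in
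preprocessing can be verified in $n^{O(f)}$ time and repeated if it fails. This
proves the upper bound of Theorem~\ref{thm:main}.

\subsection{The fault tolerant subgraph}

Recall that $R_0=V$. Let $G'$ consist of the edges in the sets $\WW_1$ of all
$o\in R_0$. There are $\tO(nN)$ of them. If $0<d_F(s,o)<\infty$, then by $(\ast)$ the
graph $G'-F$ has an edge $zo$ with $d_F(s,z)=d_F(s,o)-1$. Induction on $d_F(s,o)$
proves Theorem~\ref{thm:subgraph}.

\section{The Size is Near-Optimal}\label{sec:lower}

The lower bound is an encoding argument on the graphs of Parter~\cite{Par15}. We
include a version of the construction for completeness.

Fix an integer $k\ge1$. We define rooted trees $\Gamma_j$, each with $k^j$
distinguished leaves, called \emph{tips}, whose depths are $k^j$ consecutive
integers. The tree $\Gamma_0$ is a single tip. To build $\Gamma_j$, take a path
$u_1\dots u_k$ rooted at $u_1$. Join each $u_i$ to the root of its own copy of
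$\Gamma_{j-1}$ by a path of length $1+(k-i)(k^{j-1}+1)$. That root has depth
$k+(k-i)k^{j-1}$. So the depths of the tips are again consecutive, and later copies
have shallower tips. By induction, $\Gamma_f$ has at most $Ck^{f+1}$ vertices, for
a constant $C=C(f)$.

For a tip $x$ in copy $i$, delete the edge $u_iu_{i+1}$ if $i<k$, and recurse in
copy $i$. This gives a set $F_x$ of at most $f$ edges. After its deletion, $x$ is
the unique shallowest tip connected to the root.

Put $\sigma'=\min\{\sigma,\lfloor n/(2C)\rfloor\}$ and
$k=\lfloor(n/(2C\sigma'))^{1/(f+1)}\rfloor$. Take $\sigma'$ copies of $\Gamma_f$, and
fix a set of $\sigma$ sources that includes their roots. There are
$\sigma'k^f=\Omega(N)$ tips and at least $n/2$ unused vertices. Place an arbitrary
bipartite graph between the tips and the unused vertices.

Let $x$ be a tip in the tree with root $s$, and let $t$ be an unused vertex. Then
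$d_{F_x}(s,t)=\operatorname{depth}(x)+1$ if and only if $xt$ is an edge. So the
answers to the queries determine the bipartite graph. There are $2^{\Omega(nN)}$
such graphs, and hence one of them needs $\Omega(nN)$ bits. This completes the proof
of Theorem~\ref{thm:main}.

\end{document}
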